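\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[Collapsed aspherical manifolds]{Novikov--Shubin invariants of collapsed aspherical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a closed aspherical manifold carries a metric of small volume with Ricci curvature bounded from below, then all its Novikov--Shubin invariants are at least $1$. Hence the positivity conjecture of Lott and L\"uck holds for every closed aspherical manifold with zero minimal volume or with an $\F$-structure, whatever its fundamental group. The bound $1$ is optimal in every odd dimension. It comes from an estimate for the spectral density which is optimal in dimension three, including its logarithmic factor.
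\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian $n$-manifold with universal cover $\widetilde M$, and let $\Delta_p$ be the Laplacian on the $L^2$ forms of degree $p$ on $\widetilde M$. Write $N_p(\lambda)$ for the von Neumann trace of the spectral projection of $\Delta_p$ associated with $[0,\lambda^2]$. The behaviour of $N_p$ near zero defines two homotopy invariants, the {\it $L^2$-Betti number} $b_p^{(2)}(M):=N_p(0)$ and the {\it Novikov--Shubin invariant}
\[\alpha_p(M):=\liminf_{\lambda\to0^+}\frac{\log\,(N_p(\lambda)-N_p(0))}{\log\lambda}\in[0,\infty].\]
In this normalization the circle has $\alpha_0=1$. Our general reference is \cite{L1}.

J. Lott and W. L\"uck \cite{LL} conjectured that $\alpha_p(M)$ is always positive, and proved it for $3$-manifolds satisfying geometrization. \L. Grabowski \cite{Gra} found counterexamples in high dimensions, after which L\"uck \cite{L2} singled out the aspherical case. A conjecture of L\"uck, in the form recorded in \cite{We}, links that case to volume: a closed orientable aspherical manifold with zero simplicial volume should have vanishing $L^2$-Betti numbers, positive Novikov--Shubin invariants and vanishing $L^2$-torsion.

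The main geometric reason for the simplicial volume to vanish is collapse. M. Gromov \cite{Gro} showed that it vanishes whenever the minimal volume
\[\MinVol(M):=\inf\{\operatorname{Vol}(M,g):\ |K_g|\leq1\}\]
is small, and more generally whenever $M$ has a metric of small volume with $\Ric\geq-(n-1)$. Such metrics are produced by the $\F$-structures of J. Cheeger and Gromov, which are systems of local torus actions that commute on overlaps. A polarized $\F$-structure forces $\MinVol(M)=0$ \cite{CG}. By a theorem of G. Paternain and J. Petean \cite{PP}, any $\F$-structure gives metrics of arbitrarily small volume with $K\geq-1$.

R. Sauer \cite{S1}, developing a strategy of Gromov, proved that collapsed aspherical manifolds have vanishing $L^2$-Betti numbers; see \cite{S2} for homology growth. These results give no power decay of $N_p$. The known positivity criteria of this kind require a symmetry of the whole manifold: a circle action \cite[Theorem 2.61]{L1}, a normal free abelian subgroup of $\pi_1(M)$ \cite{LRS}, or an elementary amenable normal subgroup \cite{We}. Graph manifolds already show that a collapsed manifold may have none of these. This leaves the following problem.

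\medskip
\noindent{\bf Question.} {\it Let $M$ be a closed aspherical manifold with $\MinVol(M)=0$. Are its Novikov--Shubin invariants positive?}
\medskip

The answer is yes, under a much weaker hypothesis and with a bound independent of the dimension.

\medskip
\noindent{\bf Theorem A.} {\it For each $n$ there is $\varepsilon(n)>0$ with the following property. Let $M$ be a closed aspherical $n$-manifold which admits a metric with $\Ric\geq-(n-1)$ whose unit balls all have volume at most $\varepsilon(n)$. Then for every Riemannian metric on $M$ there is a constant $C$ such that
\begin{equation}\label{main}
N_p(\lambda)\leq C\lambda\Big(\log\frac1\lambda\Big)^{\min(p,\,n-p)}
\qquad(0\leq p\leq n,\quad 0<\lambda\leq\tfrac12).
\end{equation}
In particular $\alpha_p(M)\geq1$ for all $p$.}
\medskip

The theorem covers all closed aspherical manifolds with $\MinVol(M)<\varepsilon(n)$ and all those with an $\F$-structure. Integrating \eqref{main}, we see that the von Neumann trace of $e^{-t\Delta_p}$ is $O(t^{-1/2}(\log t)^{\min(p,n-p)})$ as $t\to\infty$. We also see that $\widetilde M$ is of determinant class, so the $L^2$-torsion is defined, without assuming that $\pi_1(M)$ is residually finite or sofic.

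In Section 3 we show that the value $1$ occurs in each odd dimension, and that for $n=3$ and $p=1$ the order $\lambda\log(1/\lambda)$ cannot be lowered. Asphericity is needed, since the product of Grabowski's manifold with $S^3$ has zero minimal volume.

The proof has two ingredients. The first is a chain complex $T$, attached to a group $\Gamma$, which is a universal algebraic model for an $\F$-structure with $\pi_1$-injective orbits. A circle action whose orbits represent $a\in\Gamma$ contracts a chain complex at the price of a denominator $a-1$. When local contractions are patched together the denominators multiply, and the usual estimates for extensions \cite{LL,LRS} lose part of the exponent at each step. In $T$ every denominator comes with a segment in the direction of $a$, and a product of segments is zero unless their directions are independent. So only independent denominators survive, and these cost only logarithms. The same mechanism keeps the poles of logarithmic forms simple on a hyperplane arrangement; compare \cite{OS}.

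The second ingredient is that the chain complex of $\widetilde M$ is a homotopy retract of $T$. Here we pass from nilpotent groups to their centres, as in \cite{CFG}, and use Poincar\'e duality to get from the fundamental class to the whole complex, as Gromov and Sauer do for $L^2$-Betti numbers. The outcome is a topological statement.

\medskip
\noindent{\bf Theorem B.} {\it Let $f:X\to M$ be a map of non-zero degree between closed connected oriented smooth $n$-manifolds, with $M$ aspherical. Suppose that $X$ has a finite cover by connected open sets $U_i$, with no point in more than $n$ of them, such that the image of each $\pi_1(U_i)$ in $\pi_1(M)$ is finitely generated and virtually nilpotent. Then \eqref{main} holds for every Riemannian metric on $M$.}
\medskip

Two parts of L\"uck's conjecture are not treated here. We prove nothing under the sole assumption that the simplicial volume is zero. Nor do we compute the $L^2$-torsion in odd dimensions; in even dimensions, once it is defined, it vanishes by duality \cite[Chapter 3]{L1}.

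\section{Preliminaries on spectral density}

Let $\Gamma$ be a group, $\cN$ its von Neumann algebra and $\cU\supset\cN$ the algebra of affiliated operators \cite[Chapter 8]{L1}. Modules are left modules and chains have complex coefficients.

Give $M$ a finite CW structure and let $\Gamma=\pi_1(M)$. The cellular chain complex $C_*(\widetilde M)$ is a finite complex of based free $\C\Gamma$-modules. For any such complex, let $F_p(\lambda)$ be the trace of the spectral projection for $[0,\lambda^2]$ of the combinatorial Laplacian $\partial\partial^*+\partial^*\partial$ in degree $p$. By theorems of Efremov and Gromov--Shubin \cite[Theorems 2.55 and 2.68]{L1}, there is $c\geq1$ such that
\begin{equation}\label{compare}
F_p(\lambda/c)\leq N_p(\lambda)\leq F_p(c\lambda)
\end{equation}
for all small $\lambda$.

For a matrix $x$ over $\cU$, let $\nu_x(s)$ be the trace of the spectral projection of $|x|$ for $(s,\infty)$. If $u,v$ are non-zero bounded matrices, then \cite[Section 2]{FK}
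\begin{equation}\label{dist}
\nu_{x+y}(s+t)\leq\nu_x(s)+\nu_y(t),\qquad
\nu_{uxv}(\|u\|\,\|v\|\,s)\leq\nu_x(s).
\end{equation}
For $k\geq0$ put
\[\cL_k:=\{x\in\cU:\ \nu_x(s)=O(s^{-1}(\log s)^k)\ \text{as}\ s\to\infty\}.\]
By \eqref{dist}, $\cN\subset\cL_0\subset\cL_1\subset\cdots$ are $\cN$-bimodules, and a matrix satisfies the bound defining $\cL_k$ exactly when its entries do.

\begin{Lemma}\label{independent}
Let $a_1,\dots,a_k$ be a basis of a free abelian subgroup of $\Gamma$, with $k\geq1$. Then each $a_i-1$ is invertible in $\cU$, and $\prod_i(a_i-1)^{-1}\in\cL_{k-1}$.
\end{Lemma}

\begin{proof}
The von Neumann algebra of the subgroup is $L^\infty([-1,1]^k)$, with $a_j=e^{i\pi\theta_j}$, and the trace of $\cN$ restricts to the normalized Lebesgue integral. We have $|\theta_j|\leq|a_j-1|\leq\pi|\theta_j|$. For $0<\delta<1$, the set on which $|\theta_1\cdots\theta_k|<\delta$ has normalized measure $\delta\sum_{j<k}(\log(1/\delta))^j/j!$. Both claims follow.
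\end{proof}

\begin{Lemma}\label{density}
Let $C_*$ be a finite complex of based free $\C\Gamma$-modules. Suppose that $\cU\otimes_{\C\Gamma}C_*$ has a chain contraction $h$ such that, for each $p$, the matrix of $h_p:\cU\otimes C_p\to\cU\otimes C_{p+1}$ has entries in $\cL_p$. Then $F_p(\lambda)=O(\lambda(\log(1/\lambda))^p)$ as $\lambda\to0$.
\end{Lemma}

\begin{proof}
Let $e$ be the spectral projection whose trace is $F_p(\lambda)$. Then $\|\partial_pe\|\leq\lambda$ and $\|e\partial_{p+1}\|\leq\lambda$. Since
\[e=(e\partial_{p+1})h_pe+eh_{p-1}(\partial_pe),\]
the inequalities \eqref{dist} give
\[F_p(\lambda)=\nu_e(1/2)\leq\nu_{h_p}\Big(\frac1{4\lambda}\Big)+\nu_{h_{p-1}}\Big(\frac1{4\lambda}\Big).\qedhere\]
\end{proof}

\section{Two examples}

\subsection{The exponent}
Let $M$ be the product of a circle and $k\geq0$ closed hyperbolic surfaces. It is aspherical of dimension $2k+1$ and $\MinVol(M)=0$. A product of $k$ hyperbolic planes has non-zero $L^2$ harmonic $k$-forms. Multiplying them by functions on $\R$ with frequencies in $[-\lambda,\lambda]$ shows that $N_k(\lambda)\geq c\lambda$ for some $c>0$. Since $N_k(0)=0$, we get $\alpha_k(M)\leq1$.

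\subsection{The logarithm}
Let $\Sigma$ be a torus with an open disc removed, and let
\[M:=\partial(\Sigma\times\Sigma)=(\Sigma\times\partial\Sigma)\cup(\partial\Sigma\times\Sigma).\]
This is an aspherical graph manifold. So $\MinVol(M)=0$ \cite{CG} and all its $L^2$-Betti numbers vanish \cite{LL}.

\begin{Proposition}
For this manifold $N_1(\lambda)$ is not $o(\lambda\log(1/\lambda))$.
\end{Proposition}

\begin{proof}
Use a product cell structure in which $\partial\Sigma$ has one vertex and one edge. Let $a$ and $b$ be the classes of $\{\mathrm{pt}\}\times\partial\Sigma$ and $\partial\Sigma\times\{\mathrm{pt}\}$. They form a basis of the fundamental group of the incompressible torus $S=\partial\Sigma\times\partial\Sigma$. The cells of $S$ have lifts $v,e_a,e_b,t$ with
\[\partial e_a=(a-1)v,\quad\partial e_b=(b-1)v,\quad\partial t=(a-1)e_b-(b-1)e_a.\]

The group $G=\pi_1(\Sigma\times\{\mathrm{pt}\})$ is non-amenable, so its Laplacian in degree zero has a bounded inverse. Hence there is a $1$-chain $w_1$ on the lift of $\Sigma\times\{\mathrm{pt}\}$, with coefficients in the von Neumann algebra of $G$, such that $\partial w_1=v$. As $a$ commutes with $G$, the $2$-chain $u_1=w_1\times e_a$ satisfies $\partial u_1=e_a-(a-1)w_1$. The other half of $M$ gives in the same way $w_2,u_2$ with $\partial u_2=e_b-(b-1)w_2$. Then
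\[z:=t+(b-1)u_1-(a-1)u_2\quad\text{has}\quad\partial z=(a-1)(b-1)(w_2-w_1).\]
Duality and non-amenability give $H^3(M,S;\cN)\cong H_0(M\setminus S;\cN)=0$. So the cocycle $t\mapsto1$ on $S$ extends to an $\cN$-linear map $\zeta:\cN\otimes C_2(\widetilde M)\to\cN$ with $\zeta\partial=0$.

Let $\cL'$ be the bimodule of all $x\in\cU$ with $\nu_x(s)=o(s^{-1}\log s)$, and suppose that the proposition is false. The combinatorial Laplacians $\Delta$ are invertible over $\cU$, and $h=\partial^*\Delta^{-1}$ is a chain contraction. Since $\|\partial^*\Delta^{-1/2}\|\leq1$, we have $\nu_{h_1}(s)\leq F_1(1/s)$. By \eqref{compare}, the entries of $h_1$ lie in $\cL'$. Applying $\zeta$ to $z=h\partial z+\partial hz$ gives
\[1+(b-1)\zeta(u_1)-(a-1)\zeta(u_2)=(a-1)(b-1)x,\qquad x\in\cL'.\]
Let $q$ be the joint spectral projection on which $|a-1|,|b-1|\leq\delta$, and put $y=q(a-1)^{-1}(b-1)^{-1}$. Then
\[y\,\big(1+q(b-1)\zeta(u_1)-q(a-1)\zeta(u_2)\big)=qx.\]
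For small $\delta>0$ the bracket is invertible in $\cN$, so $y\in\cL'$. But the computation in Lemma \ref{independent}, restricted to a small square, shows that $\nu_y(s)\geq cs^{-1}\log s$ for large $s$, with $c>0$. This is a contradiction.
\end{proof}

\section{A chain complex built from tori}

In this section $\Gamma$ is any non-trivial torsion-free group, and $\cA$ is the set of its non-trivial finitely generated abelian subgroups.

\subsection{Polyhedral chains}
For $A\in\cA$, let $P_j(A)$ be the complex vector space of $j$-dimensional currents on $A\otimes\R$ spanned by the oriented affine $j$-simplices. Since we work with currents, a simplex equals its subdivisions and a degenerate simplex is zero. Define the product $cc'$ as the push-forward of $c\times c'$ under addition. With the usual boundary, $P(A)=\bigoplus_jP_j(A)$ is a graded commutative differential algebra. It is augmented by sending each point to $1$. The lattice points span a copy of $\C A$ in $P_0(A)$. Injective homomorphisms of the groups induce homomorphisms of these augmented differential algebras.

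For $a\in A$ let $e_a$ be the segment from the origin to $a$. Then
\begin{equation}\label{segment}
\partial e_a=a-1.
\end{equation}
The product $e_{a_1}\cdots e_{a_k}$ is the push-forward of the unit cube under the linear map with columns $a_1,\dots,a_k$. Therefore
\begin{equation}\label{dependent}
e_{a_1}\cdots e_{a_k}=0\quad\text{if $a_1,\dots,a_k$ are linearly dependent.}
\end{equation}

\begin{Lemma}\label{free}
Each $P_j(A)$ is a free $\C A$-module.
\end{Lemma}

\begin{proof}
Distinct affine $j$-planes meet in a set of $j$-dimensional measure zero. Hence $P_j(A)=\bigoplus_WP_W$, where $P_W$ consists of the currents carried by the $j$-plane $W$. The group $A$ permutes the summands. The stabilizer $A_W$ is a discrete group of translations of $W$, so it has a convex polyhedral fundamental domain $D$, possibly unbounded. Cutting along the translates of $D$ shows that $P_W$ is the direct sum of the $A_W$-translates of the space of currents in $P_W$ supported in $D$. Thus $P_W$ is free over $\C A_W$, and the module induced from it is free over $\C A$.
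\end{proof}

\subsection{The complex $T$}
Put
\[E(A):=\C\Gamma\otimes_{\C A}P(A).\]
By Lemma \ref{free} this is an augmented complex of free $\C\Gamma$-modules. For $A,B\in\cA$, let $H(A,B)\subset E(B)$ be the subcomplex of vector spaces spanned by the elements $g\otimes c'$ with $g^{-1}Ag\subset B$. For such a $g$, write $c\mapsto c^g$ for the homomorphism $P(A)\to P(B)$ induced by $a\mapsto g^{-1}ag$. As $B$ is abelian, it depends only on $gB$. Define
\begin{equation}\label{product}
E(A)\otimes_\C H(A,B)\longrightarrow E(B),\qquad
(x\otimes c)\cdot(g\otimes c'):=xg\otimes c^gc'.
\end{equation}
This is well defined, because $xag\otimes c^gc'=xg\otimes(ac)^gc'$ for $a\in A$, and $xgb\otimes c^{gb}c'=xg\otimes c^g(bc')$ for $b\in B$. It is a $\Gamma$-linear chain map compatible with the augmentations. It sends $H(A',A)\otimes H(A,B)$ into $H(A',B)$, it is associative, and $1_A:=1\otimes1\in H(A,A)$ is a unit.

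We form the associated bar construction
\[T:=\bigoplus_{m\geq0}\ \bigoplus_{A_0,\dots,A_m\in\cA}
E(A_0)\otimes H(A_0,A_1)\otimes\cdots\otimes H(A_{m-1},A_m).\]
The tensor products are over $\C$, and the degree of $y_0\otimes\cdots\otimes y_m$ is $m+\sum_i\deg y_i$. For $m\geq1$ and $0\leq i<m$, let $d_i$ multiply $y_i$ and $y_{i+1}$, and let $d_m$ apply the augmentation to $y_m$. Put $\delta=\sum_i(-1)^id_i$, with $\delta=0$ for $m=0$. The differential is
\[\partial=\delta+(-1)^m\partial',\]
where $\partial'$ is the differential of the tensor product. The group $\Gamma$ acts on the first factor. So $T$ is a non-negatively graded complex of free $\C\Gamma$-modules, augmented through the summands with $m=0$.

For $A\in\cA$, let $T[A]\subset T$ be the subcomplex spanned by the tensors whose first factor lies in $H(A,A_0)$.

\begin{Lemma}\label{carrier}
We have $gT[A]=T[gAg^{-1}]$ for $g\in\Gamma$, and $T[A']\subset T[A]$ whenever $A\subset A'$. The augmented complex $T[A]\to\C$ is exact.
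\end{Lemma}

\begin{proof}
The first two assertions are immediate from the definition of $H(A,A_0)$. For the last one, set
\[s(1)=1_A,\qquad s(y_0\otimes\cdots\otimes y_m)=1_A\otimes y_0\otimes\cdots\otimes y_m.\]
Then $d_0s=1$ and $d_{i+1}s=sd_i$, where for $m=0$ we read $d_0$ as the augmentation. Also $s$ commutes with $\partial'$ and raises $m$ by one. Hence $s$ contracts the augmented complex.
\end{proof}

\subsection{A contraction with independent denominators}
We regard $T$ as a subcomplex of $\cU\otimes_{\C\Gamma}T$.

\begin{Proposition}\label{contraction}
The complex $\cU\otimes_{\C\Gamma}T$ has a $\cU$-linear chain contraction $h$ such that, for every $t\in T_p$, the chain $h(t)$ is a finite sum $\sum_jx_jt_j$ with $x_j\in\cL_p$ and $t_j\in T_{p+1}$.
\end{Proposition}

\begin{proof}
For each $A\in\cA$ choose an element $a\neq1$ of $A$. On
$\cU\otimes_{\C\Gamma}E(A)=\cU\otimes_{\C A}P(A)$ define
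\[\kappa(u\otimes c):=u(a-1)^{-1}\otimes e_ac.\]
This makes sense because $(a-1)^{-1}$ commutes with $\C A$. By \eqref{segment} we have $\partial(e_ac)+e_a\partial c=(a-1)c$, so $\kappa$ is a chain contraction.

Let $K$ act on $\cU\otimes T$ as $(-1)^m\kappa$ on the first factor. Then
\[\partial K+K\partial=1+R,\qquad R:=\delta K+K\delta.\]
The operator $R$ lowers $m$, so $1+R$ is invertible, with inverse $\sum_j(-R)^j$, a finite sum on each chain. The displayed identity shows that $1+R$ commutes with $\partial$. Hence
\[h:=K\sum_{j\geq0}(-R)^j\]
is a chain contraction.

To control its coefficients, let $\Lambda$ be the complex span of the elements
\begin{equation}\label{log}
\Big(x\prod_{i=1}^k(a_i-1)^{-1}\otimes e_{a_1}\cdots e_{a_k}c\Big)\otimes y_1\otimes\cdots\otimes y_m.
\end{equation}
Here $k\geq0$, $x\in\Gamma$, the $a_i$ are non-trivial elements of $A_0$, repetitions being allowed, and $c\in P(A_0)$ and $y_j\in H(A_{j-1},A_j)$ are homogeneous. Taking $k=0$ shows that $T\subset\Lambda$.

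The operator $K$ adds one denominator together with its segment, so it preserves $\Lambda$. The maps $d_i$ with $i\geq1$ do not change the first factor. If $y_1=g\otimes c'$ and $b_i=g^{-1}a_ig\in A_1$, then by \eqref{product} the map $d_0$ replaces the first two factors of \eqref{log} by
\[xg\prod_{i=1}^k(b_i-1)^{-1}\otimes e_{b_1}\cdots e_{b_k}c^gc'.\]
So $\delta$ preserves $\Lambda$ as well, and therefore $h(T)\subset\Lambda$.

Finally, consider a non-zero element \eqref{log} of degree $p+1$. Then $k\leq p+1$, and $a_1,\dots,a_k$ are linearly independent by \eqref{dependent}. Lemma \ref{independent} shows that its coefficient $x\prod_i(a_i-1)^{-1}$ lies in $\cL_p$.
\end{proof}

\section{Covers with virtually nilpotent groups}

We now prove Theorem B. Let $\Gamma=\pi_1(M)$, which is torsion-free because $M$ is aspherical. Triangulate $M$ and put $C_*=C_*(\widetilde M)$. This is a finite free resolution of $\C$ over $\C\Gamma$.

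\begin{Proposition}\label{retract}
Under the hypotheses of Theorem B, there are $\C\Gamma$-chain maps $i:C_*\to T$ and $r:T\to C_*$ such that $ri$ is chain homotopic to the identity.
\end{Proposition}

\begin{proof}
Let $\widehat X\to X$ be the pull-back of $\widetilde M\to M$, and let $\hat f:\widehat X\to\widetilde M$ be the lift of $f$. Cover $\widehat X$ by the components of the preimages of the $U_i$, and let $Q$ be the nerve of this cover. It is a simplicial complex of dimension at most $n-1$ on which $\Gamma$ acts. The vertices of a simplex $\sigma$ lie over distinct sets $U_i$, so the stabilizer $\Gamma_\sigma$ fixes $\sigma$ pointwise. Each vertex stabilizer is conjugate to the image of some $\pi_1(U_i)$. A partition of unity on $X$ gives an equivariant map $\varphi:\widehat X\to Q$.

Let $Q_0\subset Q$ be the subcomplex of simplices with non-trivial stabilizer. Put
\[Y:=Q\times\widetilde M,\qquad Y_0:=Q_0\times\widetilde M.\]
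The diagonal action on these spaces is free. Denote by $\pi$ the projections to $\widetilde M$, and also the induced maps of the quotients.

\medskip
\noindent{\it Step 1: $C_*$ is a homotopy retract of $C_*(Y_0)$.}
Filter the pair $(Y/\Gamma,Y_0/\Gamma)$ by the skeleta of $Q$. An orbit of simplices $\sigma$ outside $Q_0$ contributes one copy of $(\sigma,\partial\sigma)\times\widetilde M$. Since $\widetilde M$ is contractible, the homology of this pair is concentrated in degree $\dim\sigma\leq n-1$. Hence $H_n(Y/\Gamma,Y_0/\Gamma)=0$.

It follows that the image of $[X]$ under the map $X\to Y/\Gamma$ induced by $(\varphi,\hat f)$ comes from $H_n(Y_0/\Gamma)$. Dividing by $\deg f$, we obtain $y\in H_n(Y_0/\Gamma;\C)$ with $\pi_*y=[M]$.

Let $C^*=\operatorname{Hom}_{\C\Gamma}(C_*,\C\Gamma)$, made into a complex of left modules by the involution $g\mapsto g^{-1}$. Cap product with a cycle representing $y$ gives a chain map
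\[C^{n-*}\longrightarrow C_*(Y_0),\qquad u\longmapsto\pi^*u\cap y.\]
By naturality, its composite with $\pi_*$ is homotopic to $u\mapsto u\cap[M]$. This last map is a chain homotopy equivalence by Poincar\'e duality. So $\pi_*:C_*(Y_0)\to C_*$ has a right homotopy inverse.

\medskip
\noindent{\it Step 2: commuting abelian groups on $Q_0$.}
There are finitely many orbits of vertices. So we can choose $\ell\geq1$ such that, in every vertex stabilizer, the $\ell$-th powers generate a nilpotent group. For a simplex $\sigma$ of $Q_0$, let $G_\sigma$ be the group generated by the $\ell$-th powers of the elements of $\Gamma_\sigma$. It is nilpotent and finitely generated, and it is non-trivial because $\Gamma$ is torsion-free. Its centre $Z_\sigma$ therefore belongs to $\cA$.

If $\sigma\subset\sigma'$, then $Z_{\sigma'}\subset G_{\sigma'}\subset G_\sigma$, so $Z_{\sigma'}$ commutes with $Z_\sigma$. Thus a simplex $s=(\sigma_0\subset\cdots\subset\sigma_k)$ of the barycentric subdivision of $Q_0$ determines a group
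\[A_s:=\langle Z_{\sigma_0},\dots,Z_{\sigma_k}\rangle\in\cA,\]
and $A_s\subset A_{s'}$ if $s\subset s'$. For a simplex $\omega=(s_0\subset\cdots\subset s_j)$ of the second barycentric subdivision, put $A(\omega):=A_{s_0}$. Then
\begin{equation}\label{monotone}
A(g\omega)=gA(\omega)g^{-1},\qquad A(\omega')\supset A(\omega)\ \text{ for every face $\omega'$ of $\omega$.}
\end{equation}

\medskip
\noindent{\it Step 3: $\pi_*$ factors through $T$ up to homotopy.}
Give $Y_0$ the cells $\omega\times\tau$, with $\omega$ as above and $\tau$ a simplex of $\widetilde M$. The group $\Gamma$ permutes them freely. We construct an augmentation-preserving $\C\Gamma$-chain map $j:C_*(Y_0)\to T$ with $j(\omega\times\tau)\in T[A(\omega)]$.

Proceed by induction on dimension, choosing one cell in each orbit. A vertex is sent to $1_{A(\omega)}$. For a cell of positive dimension, \eqref{monotone} and Lemma \ref{carrier} show that $j\partial(\omega\times\tau)$ is a cycle of the augmented complex $T[A(\omega)]\to\C$. This complex is exact, so we may choose a chain in $T[A(\omega)]$ bounded by that cycle. Now extend equivariantly; by \eqref{monotone} and Lemma \ref{carrier} the required inclusion holds on the whole orbit.

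Since $T$ is a non-negatively graded free complex and $C_*$ is a resolution, there is an augmentation-preserving $\C\Gamma$-chain map $r:T\to C_*$. Both $rj$ and $\pi_*$ are augmentation-preserving maps from a free complex to a resolution, so they are homotopic. Let $i$ be the right homotopy inverse from Step 1, followed by $j$. Then $ri\simeq1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $i$ and $r$ from Proposition \ref{retract}, and write $1-ri=\partial s+s\partial$ with $s$ linear over $\C\Gamma$. Extend these maps to coefficients in $\cU$, and let $h$ be the contraction of Proposition \ref{contraction}. Then $rhi+s$ is a contraction of $\cU\otimes C_*$.

If $c$ is a basis element of $C_p$, then $hi(c)=\sum_jx_jt_j$ with $x_j\in\cL_p$, and so $rhi(c)=\sum_jx_jr(t_j)$. The coordinates of $r(t_j)$ and of $s(c)$ lie in $\C\Gamma$. Hence the matrix of $rhi+s$ in degree $p$ has entries in $\cL_p$. Lemma \ref{density} and \eqref{compare} give
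\[N_p(\lambda)=O\big(\lambda(\log(1/\lambda))^p\big)\qquad(\lambda\to0).\]
The Hodge star shows that $N_p=N_{n-p}$, so the exponent $p$ can be replaced by $\min(p,n-p)$. As $N_p$ is finite and non-decreasing, enlarging the constant gives \eqref{main} on all of $(0,\frac12]$.
\end{proof}

\section{Proof of Theorem A}

We use two known results. The first is the generalized Margulis lemma of Kapovitch--Wilking \cite{KW} and Breuillard--Green--Tao \cite[Section 11]{BGT}. It provides $\mu(n)>0$ such that, in a closed $n$-manifold with $\Ric\geq-(n-1)$, the loops of length at most $\mu(n)$ at any point generate a virtually nilpotent subgroup of the fundamental group.

The second is L. Guth's width theorem \cite{Gu}. It provides $\eta(n)>0$ such that, if all balls of radius $R$ in a closed $n$-manifold have volume at most $\eta(n)R^n$, then there is a continuous map to a simplicial complex of dimension at most $n-1$ whose fibres have diameter at most $2R$.

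Set $R=\min(1,\mu(n)/12)$ and $\varepsilon(n)=\eta(n)R^n$. Give $M$ a metric as in the hypothesis of Theorem A. Then Guth's theorem applies. Subdivide the target finely and pull back the open stars of the vertices. Passing to components and then to a finite subcover, we obtain a cover of $M$ by connected open sets $U_i$ of diameter at most $3R$, with no point in more than $n$ of them.

If $x\in U_i$, then $U_i\subset B(x,4R)$. A loop at $x$ in this ball can be cut into short arcs whose endpoints are joined to $x$ by minimizing geodesics. So it is homotopic to a product of loops of length at most $12R\leq\mu(n)$. Such loops represent finitely many classes, and they generate a virtually nilpotent group. Every subgroup of a finitely generated virtually nilpotent group is again of this kind. In particular, so is the image of $\pi_1(U_i)$ in $\pi_1(M)$.

If $M$ is orientable, apply Theorem B with $f$ the identity. Otherwise, apply it to the orientation double cover and the components of the preimages of the $U_i$. Passing to this cover only multiplies $N_p$ by $2$, so \eqref{main} holds in both cases. It gives $N_p(0)=0$ and $\alpha_p(M)\geq1$. \qed

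\end{document}
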